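\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dnorm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Curves in quotients of the Drinfeld plane]{On the monodromy of curves in compact quotients of the Drinfeld plane}
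\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the Griffiths--Schmid question on the arithmeticity of monodromy for the projective surfaces uniformized by Drinfeld's plane, over any non-archimedean local field. The monodromy group of the normalization of any curve on such a surface has finite index in the uniformizing lattice. No hypothesis on the singularities or the self-intersection of the curve is needed, in contrast with the case of complex ball quotients. We also give a sharp lower bound for the growth of monodromy groups in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a compact quotient of the complex two-dimensional ball by a torsion-free lattice $\Gamma$, and let $X\to S$ be a non-constant holomorphic map from a compact Riemann surface. Its \textit{monodromy group} is the image of $\pi_1(X)$ in $\Gamma$. Asking whether this group has finite index is an instance of the question of Griffiths and Schmid \cite{GS75} on the arithmeticity of monodromy. Over $\CC$, their question has a negative answer in general \cite{DM86,Nor86}, and finite index already fails for curves on $S$. A totally geodesic curve gives a subgroup of infinite index. So does a general fiber of a map from $S$ onto a curve of positive genus, and in that case the subgroup is even Zariski dense, that is, \textit{thin}. To obtain finite index one imposes a positivity condition. The basic result is the weak Lefschetz theorem of Nori \cite{Nor83} (see also \cite{NR98}), which applies to the normalization of a nodal curve whose self-intersection exceeds twice its number of nodes.

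In the present paper, we take up the same question for the non-archimedean counterparts of these surfaces, and we show that it has a positive answer for every curve.

We begin with some notation. Let $K$ be a non-archimedean local field of any characteristic, with ring of integers $\cO$, uniformizer $\varpi$ and residue field of order $q$. We normalize $|\varpi|=q^{-1}$ and let $\CC_K$ be the completion of an algebraic closure of $K$. Analytic spaces are taken over $\CC_K$ in the sense of Berkovich. For $r\geq 2$, \textit{the Drinfeld period domain} is
\[
\Omega^r:=\PP^{r-1,\an}\setminus\{K\text{-rational hyperplanes}\},
\]
and we call $\Omega^3$ \textit{the Drinfeld plane}. If $\Gamma\subset\PGL_r(K)$ is discrete and torsion-free, then $\Omega^r\to\Gamma\backslash\Omega^r$ is a topological covering. Given a smooth connected projective curve $X$ over $\CC_K$ and a morphism $f:X^{\an}\to\Gamma\backslash\Omega^r$, \textit{the monodromy group of $f$} is the stabilizer in $\Gamma$ of a connected component of $X^{\an}\times_{\Gamma\backslash\Omega^r}\Omega^r$. Equivalently, it is the image of the topological fundamental group of $X^{\an}$. It is well defined up to conjugation.

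When $\Gamma$ is cocompact, Mustafin \cite{Mus78} and Kurihara \cite{Kur80} showed that $\Gamma\backslash\Omega^r$ is the analytification of a smooth projective variety $S_\Gamma$. For $r\geq3$ the lattice $\Gamma$ is arithmetic \cite{Mar91,Ven88}. The surfaces obtained for $r=3$ include Mumford's fake projective plane \cite{Mum79} and the components of certain unitary Shimura surfaces \cite{RZ96,Var98}.

The closest earlier work that we know of is due to Breuer and Pink \cite{BP05}, and it concerns Drinfeld modular varieties, which are non-compact quotients of $\Omega^r$. They proved that the monodromy group of a non-isotrivial family of Drinfeld modules without extra endomorphisms has open closure in the ad\`elic special linear group. For a smooth ample curve on $S_\Gamma$, the algebraic Lefschetz theorem similarly shows that the monodromy group maps onto every finite quotient of $\Gamma$. Both statements are about a completion of the monodromy group, so they do not exclude thin groups. Our main result, proved as Theorem \ref{T:main}, is about the group itself.

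\begin{theorem}\label{T:I1}
Let $\Gamma\subset\PGL_3(K)$ be a torsion-free cocompact lattice and let $f:X\to S_\Gamma$ be a non-constant morphism from a smooth connected projective curve. Then the monodromy group of $f$ has finite index in $\Gamma$.
\end{theorem}

Applying this to the normalization of a curve, we obtain the following geometric form (Corollary \ref{C:components}).

\begin{corollary}\label{C:I1}
The preimage in $\Omega^3$ of any algebraic curve on $S_\Gamma$ has only finitely many irreducible components.
\end{corollary}

The ambient lattice plays only a small part in the proof. We deduce Theorem \ref{T:I1} from a statement on arbitrary discrete groups (Theorem \ref{T:discrete}).

\begin{theorem}\label{T:I2}
Let $\Gamma\subset\PGL_3(K)$ be discrete and torsion-free, and let $X$ be a smooth connected projective curve. The monodromy group of a non-constant morphism $X^{\an}\to\Gamma\backslash\Omega^3$ either fixes a point of $\PP^2(K)$ or is a lattice in $\PGL_3(K)$.
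\end{theorem}

The first step of our argument works in every dimension. For $g\in\PGL_r(K)$ represented by a matrix $(g_{ij})$, set $\dnorm{g}:=\max_{i,j}|g_{ij}|/|\det(g_{ij})|^{1/r}$. The following is proved as Theorem \ref{T:growth}.

\begin{theorem}\label{T:I3}
Let $r\geq2$, let $\Gamma\subset\PGL_r(K)$ be discrete and torsion-free, and let $\Delta$ be the monodromy group of a non-constant morphism from a smooth connected projective curve to $\Gamma\backslash\Omega^r$. Then
\[
\sum_{\delta\in\Delta}\max\{\dnorm{\delta},\dnorm{\delta^{-1}}\}^{-r}=\infty.
\]
\end{theorem}

Since a compact quotient has no cusps, the criteria for arithmeticity based on unipotent elements are not available. We study instead the random walk on the skeleton of the covering of $X^{\an}$ with group $\Delta$. By averaging logarithms of units, we attach a positive harmonic function on this graph to each point of $\PP^{r-1}(K)$ (Proposition \ref{P:kernel}). These functions bound the transition probabilities of the walk and give Theorem \ref{T:I3}. For $r=3$, the resulting lower bound on the growth of $\Delta$ has exactly the same exponent as the upper bound satisfied by all discrete subgroups of infinite covolume (Proposition \ref{P:count}). So there is no contradiction at the level of exponents. However, the two bounds together force the logarithm of the middle singular value after $n$ steps to be of size $O(\log n)$. We prove that its mean square grows at least linearly in $n$ (Theorem \ref{T:variance}). The reason is that otherwise the limit set of $\Delta$ would define a null polarity of the projective plane, and no such polarity exists.

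\begin{remark}
The exponent in Theorem \ref{T:I3} cannot be improved for even $r$, and Theorem \ref{T:I2} fails for $r=4$ (Example \ref{Ex:1}). For $r\geq4$, it remains to decide whether a Zariski dense monodromy group in a cocompact lattice must have finite index. We do not answer this. Our method does not reach it, because the lower and upper bounds on growth no longer meet.
\end{remark}

The paper is organized in the following way. In \S2, we collect facts on norms and set up the random walk. In \S3, we construct the harmonic functions and prove Theorem \ref{T:I3}. In \S4, we study the middle singular value. In \S5, we bound the growth of groups of infinite covolume and prove Theorem \ref{T:I2} and Theorem \ref{T:I1}.

\section{Preliminaries and Background}

Throughout, $\log$ denotes the logarithm to base $q$. We let $r\geq2$, $V:=K^r$ and $G:=\PGL(V)$. We regard the elements of $V$ as linear forms on $\PP^{r-1}$, so that points of $\PP^{r-1}(K)$ correspond to hyperplanes of $V$. We write $\PP(V)$ and $\PP(V^*)$ for the compact spaces of lines in $V$ and in its dual.

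\subsection{Norms}
All norms are ultrametric. A basis $e_1,\dots,e_r$ is \textit{orthogonal} for a norm if $\dnorm{\sum c_ie_i}=\max_i|c_i|\dnorm{e_i}$. By Goldman and Iwahori \cite{GI63}, every norm on $V$ has an orthogonal basis adapted to any given flag, and any two norms have a common orthogonal basis. The number $\prod_i\dnorm{e_i}/|\det(e_1,\dots,e_r)|$ is the same for all orthogonal bases. We call the norm \textit{normalized} if this number is $1$.

Let $\cB$ be the set of normalized norms, and write $\dnorm{\cdot}_x$ for the norm $x\in\cB$. The group $G$ acts on $\cB$ by $\dnorm{v}_{gx}=|\det g|^{1/r}\dnorm{g^{-1}v}_x$. We also write $\dnorm{\cdot}_x$ for the dual norm on $V^*$. The dual of an orthogonal basis is orthogonal, and $\dnorm{e_i^*}_x=\dnorm{e_i}_x^{-1}$.

For non-zero $v\in V$ and $\xi\in V^*$, we set
\[
\alpha_v(x,y):=\log\frac{\dnorm{v}_y}{\dnorm{v}_x},\qquad \beta_\xi(x,y):=\log\frac{\dnorm{\xi}_y}{\dnorm{\xi}_x}.
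\]
These are continuous functions of the lines spanned by $v$ and $\xi$, and they are invariant under the simultaneous action of $G$. Given $x,y\in\cB$, choose a common orthogonal basis, ordered so that the numbers $a_i(x,y):=\alpha_{e_i}(x,y)$ are non-increasing in $i$. We say that such a basis is \textit{adapted to $(x,y)$}. We have $\sum_ia_i(x,y)=0$. Put
\begin{equation}\label{E:AB}
\begin{split}
A(x,y)&:=a_1(x,y)=\max_v\alpha_v(x,y)=-\min_\xi\beta_\xi(x,y),\\
B(x,y)&:=-a_r(x,y)=\max_\xi\beta_\xi(x,y)=A(y,x).
\end{split}
\end{equation}
Both functions are non-negative and satisfy the triangle inequality. Their sum $D:=A+B$ is a $G$-invariant metric on $\cB$. If $\mathfrak{o}$ is the standard sup norm, then
\begin{equation}\label{E:matrixnorm}
A(\mathfrak{o},g\mathfrak{o})=\log\dnorm{g^{-1}},\qquad B(\mathfrak{o},g\mathfrak{o})=\log\dnorm{g}.
\end{equation}
In particular, the sets $\{g\in G\mid D(x,gx)\leq R\}$ are compact. When $r=3$, we have
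\begin{equation}\label{E:middle}
a_2=B-A,\qquad 2\max\{A,B\}=D+|a_2|.
\end{equation}

Our first lemma says that a random vector nearly attains the maximum in \eqref{E:AB}.

\begin{lemma}\label{L:random}
Let $m_x$ and $m_x^*$ be the Haar probability measures on the closed unit balls of $\dnorm{\cdot}_x$ in $V$ and in $V^*$. The integrals
\[
\int\bigl(A(x,y)-\alpha_v(x,y)\bigr)^2dm_x(v),\qquad\int\bigl(B(x,y)-\beta_\xi(x,y)\bigr)^2dm^*_x(\xi)
\]
are bounded independently of $x,y\in\cB$.
\end{lemma}
\begin{proof}
Scale an adapted basis so that $q^{-1}<\dnorm{e_i}_x\leq1$. The unit ball is then $\bigoplus_i\cO e_i$. For $v=\sum c_ie_i$ in this ball, we have $\dnorm{v}_y\geq|c_1|q^{A(x,y)-1}$, and hence $0\leq A(x,y)-\alpha_v(x,y)\leq1-\log|c_1|$. The last function is square integrable on $\cO$. The same argument applies to $V^*$.
\end{proof}

\subsection{Curves and their graphs}
A point $z\in\Omega^r$ defines a norm $v\mapsto|v(z)|$ on $V$, up to scaling. This gives a continuous $G$-equivariant map $\Omega^r\to\cB$ (see \cite{Ber95}). For non-zero $v,w\in V$, the quotient $v/w$ is an invertible analytic function on $\Omega^r$, and $|(v/w)(z)|=\dnorm{v}_z/\dnorm{w}_z$.

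Let $\Delta\subset G$ be a discrete subgroup. By \textit{a $\Delta$-curve} we mean a connected topological Galois covering $\Xi\to X^{\an}$ with group $\Delta$, where $X$ is a smooth connected projective curve, together with a non-constant $\Delta$-equivariant morphism $\Xi\to\Omega^r$. If $\Delta$ is the monodromy group of a non-constant morphism as in \S1, then the component it stabilizes is a $\Delta$-curve.

\begin{example}\label{Ex:1}
Suppose that $K$ has characteristic zero. Let $K'\subset\CC_K$ be an extension of degree $e$, let $r=2e$ and identify $V$ with $K'\oplus K'$. Sending $z$ to the map $(a,b)\mapsto az+b$ embeds Drinfeld's upper half plane for $K'$ into $\Omega^r$. This is a $\Delta$-curve for every torsion-free cocompact lattice $\Delta\subset\SL_2(K')$, and $X$ is a Mumford curve. The number of $\delta\in\Delta$ with $\dnorm{\delta}\leq T$ is $O(T^{r})$. Hence the series in Theorem \ref{T:I3} converges for every exponent larger than $r$. For $e\geq2$, the group $\Delta$ acts irreducibly on $V$ and is not a lattice in $G$.
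\end{example}

\textit{From now until the end of \S4, we fix a discrete group $\Delta$ and a $\Delta$-curve $\Xi$.} Constants denoted by $C$, and those implied by $O(1)$, depend only on these data and on the graph chosen below.

By semistable reduction (see \cite{BPR13}), there is a finite set of type $2$ points of $X^{\an}$ whose complement is a disjoint union of open discs and finitely many open annuli. We enlarge it so that it has at least two elements and each annulus joins two distinct points. Let $\cV\subset\Xi$ be its preimage. Since discs and annuli are contractible, $\Xi\setminus\cV$ is again a disjoint union of open discs and open annuli. Taking the annuli as edges, we get a connected, locally finite graph with vertex set $\cV$. The group $\Delta$ acts freely on it with finite quotient, and in particular $\Delta$ is finitely generated. The length of an edge is the modulus of the annulus.

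Each vertex gives a norm through the map $\Xi\to\Omega^r\to\cB$, so the notation of \S2.1 applies to vertices. We fix a vertex $o$, and a number $L\geq1$ such that $D(x,y)\leq L$ for all adjacent vertices $x,y$.

Let $c(x,y)$ be the sum of the reciprocal lengths of the edges joining $x$ and $y$. We set
\[
c(x):=\sum_yc(x,y),\qquad p(x,y):=\frac{c(x,y)}{c(x)},\qquad (PF)(x):=\sum_yp(x,y)F(y).
\]
A function $F:\cV\to\RR$ is \textit{harmonic} if $PF=F$.

\begin{lemma}\label{L:slope}
For all non-zero $v,w\in V$, the function $x\mapsto\log(\dnorm{v}_x/\dnorm{w}_x)$ is harmonic on $\cV$.
\end{lemma}
\begin{proof}
This is the Poincar\'e--Lelong formula \cite{Thu05} (see also \cite{BPR13}) for the invertible function $u=v/w$ on $\Xi$. Indeed, $\log|u|$ is constant on each open disc and affine along the skeleton of each open annulus. Its outgoing slopes at a vertex are the orders of the reduction of a scalar multiple of $u$ at the points of a projective curve. Hence they add up to zero.
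\end{proof}

\subsection{The random walk}
Let $x_0,x_1,\dots$ be the Markov chain on $\cV$ with transition probabilities $p(x,y)$. We write $\Pr_x$ and $\EE_x$ for probability and expectation when $x_0=x$, and $p_n(x,y):=\Pr_x[x_n=y]$. The chain is reversible:
\begin{equation}\label{E:rev}
c(x)p_n(x,y)=c(y)p_n(y,x).
\end{equation}

\begin{lemma}\label{L:escape}
For all $x,y\in\cV$ and $R>0$, the set $\{z\in\cV\mid D(x,z)\leq R\}$ is finite, and $p_n(x,y)\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
The first claim holds because $\Delta$ is discrete and has finitely many orbits on $\cV$. If $\Delta$ were finite, then $\Xi$ would be a connected projective curve. All the functions $v/w$ would be constant on it, and so would be the map $\Xi\to\Omega^r$. Hence $\Delta$ is infinite, and $c$ is an invariant measure of infinite mass for our irreducible chain. The chain is therefore not positive recurrent, which gives the second claim.
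\end{proof}

For a $\Delta$-invariant function $u$ on $\cV$, let $\langle u\rangle$ be its mean over the finite set $\Delta\backslash\cV$ with weights $c(x)$. Then $\langle Pu\rangle=\langle u\rangle$. By the maximum principle, invariant harmonic functions are constant. Since the invariant functions form a finite dimensional space, it follows that
\begin{equation}\label{E:finite}
\sup|u-\langle u\rangle|\leq C\sup|u-Pu|.
\end{equation}
If $\Phi:\cV\times\cV\to\RR$ is invariant under the diagonal action of $\Delta$, then summing \eqref{E:rev} over the orbits of pairs gives
\begin{equation}\label{E:sym}
\bigl\langle x\mapsto\EE_x\Phi(x,x_n)\bigr\rangle=\bigl\langle x\mapsto\EE_x\Phi(x_n,x)\bigr\rangle.
\end{equation}

\section{Harmonic functions attached to hyperplanes}

In this section, $r\geq2$ is arbitrary. We bound the transition probabilities of the walk and then determine its drift.

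\subsection{Proof of Theorem \ref{T:I3}}
The function constructed below is a continuous version of $\log|e_\Lambda(w)|$, where $e_\Lambda$ is the exponential function of a lattice $\Lambda$ of rank $r-1$. The sum over $\Lambda$ is replaced by an integral over a hyperplane, so that it makes sense in any characteristic. For the relation between units on $\Omega^r$ and harmonic cochains or measures, see \cite{Gek20,Jun21}. Over function fields, the link between logarithms of units and powers of norms also appears in Wei's Kronecker limit formula \cite{Wei20}.

\begin{proposition}\label{P:kernel}
For each non-zero $\xi\in V^*$, there is a harmonic function $h_\xi$ on $\cV$ such that
\[
q^{1-r}\dnorm{\xi}_x^{-r}\leq h_\xi(x)\leq\dnorm{\xi}_x^{-r},\qquad x\in\cV.
\]
\end{proposition}
\begin{proof}
Let $H:=\ker\xi$ and fix $w\in V$ with $\xi(w)=1$. Normalize the Haar measure $du$ on $H$ so that, for any basis $e_1,\dots,e_{r-1}$ of $H$, the lattice $\bigoplus_i\cO e_i$ has volume $|\det(e_1,\dots,e_{r-1},w)|$. Define
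\[
h_\xi(x):=(r-1)\int_H\ln\frac{\dnorm{w+u}_x}{\dnorm{u}_x}\,du.
\]

Fix $x$, and choose an orthogonal basis for $\dnorm{\cdot}_x$ with $e_1,\dots,e_{r-1}\in H$ and $\xi(e_r)=1$. Then $\rho:=\dnorm{e_r}_x=\dnorm{\xi}_x^{-1}$. Since the norm is normalized, we have $|\det(e_1,\dots,e_{r-1},w)|=\rho\prod_{i<r}\dnorm{e_i}_x$. Hence the ball $H_t:=\{u\in H\mid\dnorm{u}_x\leq t\}$ satisfies
\begin{equation}\label{E:volume}
q^{1-r}\rho\,t^{r-1}\leq\vol(H_t)\leq\rho\,t^{r-1}.
\end{equation}
In particular, $\ln\dnorm{u}_x$ is locally integrable. The integrand defining $h_\xi(x)$ vanishes outside $H_R$, where $R:=\dnorm{w}_x\geq\rho$. So the integral converges absolutely.

We have $w-e_r\in H_R$, and $H_R$ is a group. Translation invariance and orthogonality give
\[
\int_{H_R}\ln\dnorm{w+u}_x\,du=\int_{H_R}\ln\dnorm{e_r+u}_x\,du=\int_{H_R}\ln\max\{\rho,\dnorm{u}_x\}\,du.
\]
Therefore
\[
h_\xi(x)=(r-1)\int_{H_\rho}\ln\frac{\rho}{\dnorm{u}_x}\,du=(r-1)\int_0^\rho\vol(H_t)\frac{dt}{t},
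\]
and the two inequalities follow from \eqref{E:volume}.

Finally, for each $u\neq0$ the integrand is a harmonic function of $x$, by Lemma \ref{L:slope}. Each vertex has finitely many neighbors, so $h_\xi$ is harmonic.
\end{proof}

\begin{corollary}\label{C:heat}
For all $x,y\in\cV$ and $n\geq0$, we have
\[
p_n(x,y)\leq Cq^{-r\max\{A(x,y),B(x,y)\}}.
\]
\end{corollary}
\begin{proof}
As $h_\xi$ is positive and harmonic, $h_\xi(x)\geq p_n(x,y)h_\xi(y)$. Thus $p_n(x,y)\leq q^{r-1}q^{r\beta_\xi(x,y)}$ for every $\xi$. By \eqref{E:AB}, we may choose $\xi$ with $\beta_\xi(x,y)=-A(x,y)$, which gives the bound involving $A$. The bound involving $B$ follows by exchanging $x$ and $y$ and using \eqref{E:rev}, since $c$ takes finitely many values.
\end{proof}

\begin{theorem}\label{T:growth}
The series $\sum_{\delta\in\Delta}\max\{\dnorm{\delta},\dnorm{\delta^{-1}}\}^{-r}$ diverges.
\end{theorem}
\begin{proof}
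Suppose that it converges. By \eqref{E:matrixnorm} and the finiteness of $\Delta\backslash\cV$, the bound in Corollary \ref{C:heat} with $x=o$ is then summable over $y$. Lemma \ref{L:escape} and dominated convergence give $\sum_yp_n(o,y)\to0$. This is impossible, because the sum equals $1$.
\end{proof}

\subsection{The drift}

\begin{lemma}\label{L:drift}
There exists $\lambda>0$ such that each of
\[
\EE_x\alpha_v(x,x_n),\qquad\EE_xA(x,x_n),\qquad\EE_xB(x,x_n)
\]
equals $\lambda n+O(1)$, uniformly in $x$, $v$ and $n$. Moreover, $\Delta$ stabilizes no line in $V$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:slope}, the number $u_n(x):=\EE_x\alpha_v(x,x_n)$ does not depend on $v$. Hence $u_n$ is $\Delta$-invariant. Put $\lambda:=\langle u_1\rangle$. Since $u_n=\sum_{k<n}P^ku_1$, we have $\langle u_n\rangle=\lambda n$, and $u_n-Pu_n=u_1-P^nu_1$ is bounded. Thus $u_n=\lambda n+O(1)$ by \eqref{E:finite}. Averaging over $v$ with Lemma \ref{L:random}, we get the claim for $A$.

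Next let $b_n(x):=\EE_xB(x,x_n)$. By \eqref{E:AB} and \eqref{E:sym}, we have $\langle b_n\rangle=\lambda n+O(1)$. The triangle inequality gives $|b_{n+1}-b_n|\leq L$ and $|b_{n+1}-Pb_n|\leq L$. So \eqref{E:finite} yields the claim for $B$.

Clearly $\lambda\geq0$. If $\lambda=0$, then $\EE_oD(o,x_n)$ is bounded, which contradicts Lemma \ref{L:escape}. Finally, if $\Delta$ stabilized the line $Kv$, then $\alpha_v$ would be an invariant antisymmetric function on $\cV\times\cV$, and \eqref{E:sym} would give $\lambda=0$.
\end{proof}

\section{The middle singular value}

\textit{Throughout this section, we assume that $r=3$ and that $\Delta$ stabilizes no plane in $V$.} By Lemma \ref{L:drift}, it then stabilizes no proper non-zero subspace of $V$ or of $V^*$. Our aim is Theorem \ref{T:variance}.

The probabilistic tools come from the theory of random matrix products. They are stationary measures as in Furstenberg and Kifer \cite{FK83}, contraction on average as in Le Page \cite{LP82}, and Gordin's approximation by martingales \cite{Gor69} (see also \cite{BQ16}). We give the arguments in full, since our steps are not independent and since over $K$ Zariski density alone does not prevent the variance from degenerating.

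\subsection{The drift of linear functionals}

\begin{lemma}\label{L:uniform}
For all sufficiently large $N$, we have $\EE_x\beta_\xi(x,x_N)\geq\frac34\lambda N$ for every $x\in\cV$ and every non-zero $\xi\in V^*$.
\end{lemma}
\begin{proof}
The process $(x_n,K\xi)$ induces a Feller Markov chain on the compact metrizable space $Z:=\Delta\backslash(\cV\times\PP(V^*))$. The function $\varphi(x,\xi):=\EE_x\beta_\xi(x,x_1)$ is continuous on $Z$, and
\begin{equation}\label{E:mart}
\beta_\xi(x,x_n)-\sum_{k<n}\varphi(x_k,\xi)
\end{equation}
is a martingale with bounded increments.

Let $\nu$ be an ergodic stationary probability measure on $Z$, and set $\lambda_\nu:=\int\varphi\,d\nu$. The martingale \eqref{E:mart} is almost surely $o(n)$. So by the ergodic theorem there is a pair $(x,\xi)$ such that $\beta_\xi(x,x_n)/n\to\lambda_\nu$ holds $\Pr_x$-almost surely. Every vertex is reached from $x$ with positive probability. Hence $\xi$ belongs to
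\[
W:=\Bigl\{\eta\in V^*\ \Big|\ \limsup_n\tfrac1n\log\dnorm{\eta}_{x_n}\leq\lambda_\nu\text{ almost surely, for every starting vertex}\Bigr\}.
\]
This is a $\Delta$-stable subspace, so $W=V^*$. Applying this to a basis of $V^*$, we find that $\limsup_nB(x,x_n)/n\leq\lambda_\nu$ almost surely. As $B(x,x_n)/n\leq L$, Fatou's lemma and Lemma \ref{L:drift} give $\lambda\leq\lambda_\nu$. Consequently $\int\varphi\,d\nu\geq\lambda$ for every stationary probability measure $\nu$.

Suppose that the lemma fails for a sequence $N_j\to\infty$, with corresponding starting points in $Z$. Average the laws of the first $N_j$ positions of the chain, and pass to a weak limit. By \eqref{E:mart}, we obtain a stationary probability measure $\nu$ with $\int\varphi\,d\nu\leq\frac34\lambda$. This is a contradiction.
\end{proof}

\begin{proposition}\label{P:dual}
Let $\xi\in V^*$ be non-zero. The following statements hold.
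\begin{itemize}
\item[(i)] $\inf_{y\in\cV}\dnorm{\xi}_y=0$.
\item[(ii)] $\EE_x\beta_\xi(x,x_n)=\lambda n+O(1)$, uniformly in $x$, $\xi$ and $n$.
\end{itemize}
\end{proposition}
\begin{proof}
We use the following consequence of the Azuma--Hoeffding inequality, applied at the times $0,N,2N,\dots$. Suppose that $F:\cV\to\RR$ changes by at most $3L$ along each edge and satisfies $P^NF\leq F-1$. Then, for each $s\geq0$,
\begin{equation}\label{E:azuma}
{\Pr}_x[F(x_n)\geq F(x)-s]\leq C_se^{-\kappa n},
\end{equation}
where $\kappa>0$ depends only on $N$ and $L$, and $C_s$ depends only on $N$, $L$ and $s$.

By Lemma \ref{L:uniform}, this applies to $F(y)=-\log\dnorm{\xi}_y$ for large $N$. Hence $\dnorm{\xi}_{x_n}\to\infty$ and $h_\xi(x_n)\to0$ in probability. But $\EE_xh_\xi(x_n)=h_\xi(x)>0$ for all $n$. So $h_\xi$ is unbounded, and (i) follows from Proposition \ref{P:kernel}.

To prove (ii), let $\xi'$ be linearly independent of $\xi$. The determinant identifies $\bigwedge^2V^*$ with $V$, and this is an isometry for each normalized norm. Let $v\in V$ correspond to $\xi\wedge\xi'$. Completing $\xi'$ to an orthogonal basis, we see that
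\[
d(y):=\frac{\dnorm{v}_y}{\dnorm{\xi}_y\dnorm{\xi'}_y}=\min_{t\in K}\frac{\dnorm{\xi-t\xi'}_y}{\dnorm{\xi}_y}\leq1.
\]
By Lemma \ref{L:drift} and Lemma \ref{L:uniform}, we have
\[
P^N\log d-\log d\leq\lambda N+O(1)-\tfrac32\lambda N\leq-1
\]
for some $N$ independent of $\xi$ and $\xi'$. Thus \eqref{E:azuma} gives $\Pr_x[d(x_k)\geq q^{-L}]\leq Ce^{-\kappa k}$.

Let $y,y'$ be adjacent vertices. We always have $|\beta_\xi(y,y')-\beta_{\xi'}(y,y')|\leq L$. If $d(y)<q^{-L}$, then there is a $t\in K$ for which $\xi-t\xi'$ has smaller norm than $\xi$ at both $y$ and $y'$. In that case $\xi$ and $t\xi'$ have the same norm at both vertices, and so $\beta_\xi(y,y')=\beta_{\xi'}(y,y')$. Summing over the steps of the walk, we obtain
\[
\EE_x|\beta_\xi(x,x_n)-\beta_{\xi'}(x,x_n)|\leq L\sum_{k\geq0}Ce^{-\kappa k}=O(1).
\]
We now average over $\xi'$ with Lemma \ref{L:random} to get $\EE_x\beta_\xi(x,x_n)=\EE_xB(x,x_n)+O(1)$. Lemma \ref{L:drift} completes the proof.
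\end{proof}

\subsection{Limit flags}
The next proposition is where the geometry of the projective plane enters.

\begin{proposition}\label{P:polarity}
For all non-zero $v\in V$ and $\xi\in V^*$, the function
\[
F_{v,\xi}(y):=\log\dnorm{v}_y-\log\dnorm{\xi}_y
\]
is unbounded on $\cV$.
\end{proposition}
\begin{proof}
Suppose that $F_{v,\xi}$ is bounded. Then so is $\alpha_{\delta v}(o,\cdot)-\beta_{\delta\xi}(o,\cdot)$ for each $\delta\in\Delta$. By irreducibility, there is a finite set $T\subset\Delta$ such that the translates of $v$ by $T$ span $V$ and those of $\xi$ span $V^*$. Up to bounded functions of $y$, we then have
\[
A(o,y)=\max_{\delta\in T}\alpha_{\delta v}(o,y),\qquad B(o,y)=\max_{\delta\in T}\beta_{\delta\xi}(o,y).
\]
By \eqref{E:middle}, the function $a_2(o,\cdot)$ is bounded. Since $\Delta\backslash\cV$ is finite, it follows that
\begin{equation}\label{E:bounded}
\sup_{x,y\in\cV}|a_2(x,y)|<\infty.
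\end{equation}

Consider a sequence of vertices $y$ with $D(o,y)\to\infty$. For each term, choose a basis $e_1,e_2,e_3$ adapted to $(o,y)$ and write $a_i:=a_i(o,y)$. By \eqref{E:bounded}, both $a_1-a_2$ and $a_2-a_3$ tend to infinity. If $Ke_3\to Kw$ in $\PP(V)$ and $Ke_1^*\to K\eta$ in $\PP(V^*)$, we call $(w,\eta)$ \textit{a limit flag}. Note that $\eta(w)=0$. We make two claims.
\begin{itemize}
\item[(a)] Every non-zero $\eta\in V^*$ belongs to a limit flag.
\item[(b)] If $(w,\eta)$ and $(w',\eta')$ are limit flags, then $\eta'(w)=0$ if and only if $\eta(w')=0$.
\end{itemize}

For (a), Proposition \ref{P:dual}(i) provides a sequence with $\dnorm{\eta}_y\to0$, and along it $D(o,y)\to\infty$. Write $\eta=\sum c_ie_i^*$. Then $\dnorm{c_ie_i^*}_o\leq q^{a_i}\dnorm{\eta}_y$. This tends to $0$ for $i=2,3$, by \eqref{E:bounded}. Hence $c_1e_1^*\to\eta$, and it remains to pass to a subsequence along which $Ke_3$ converges.

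For (b), put $[\eta,w]:=|\eta(w)|/(\dnorm{\eta}_o\dnorm{w}_o)$. This is a continuous function on $\PP(V^*)\times\PP(V)$ with values in $[0,1]$. Let $y$ and $y'$ run through sequences defining the two flags, and use primes for the data attached to $y'$. By orthogonality,
\[
q^{A(y,y')}=\max_i\frac{\dnorm{e_i}_{y'}}{\dnorm{e_i}_y}=\max_{i,j}\,[e_j'^{\,*},e_i]\,q^{a_j'-a_i}.
\]
After division by $q^{a_1'-a_3}$, every term with $(i,j)\neq(3,1)$ tends to $0$. Using this also with $y$ and $y'$ exchanged, we get
\[
q^{A(y,y')-(a_1'-a_3)}\longrightarrow[\eta',w],\qquad q^{A(y',y)-(a_1-a_3')}\longrightarrow[\eta,w'].
\]
The first exponent minus the second is $-a_2(y,y')-a_2+a_2'$, which is bounded by \eqref{E:bounded}. So one limit vanishes if and only if the other does. This proves (b).

We now work in the projective plane $\PP(V)$. If $(w,\eta)$ is a limit flag, we call the point $w$ \textit{a pole} of the line $\ker\eta$. By (a), every line has a pole, and the pole lies on that line. Take a line $\ell$ with a pole $w$. Take a line $\ell'$ not containing $w$, with a pole $w'$. By (b), we have $w'\notin\ell$. Let $m$ be the line through $w$ and $w'$, and let $w''$ be a pole of $m$. Since $m$ contains $w$ and $w'$, (b) shows that $w''$ lies on both $\ell$ and $\ell'$. But $m\cap\ell=\{w\}$, so $w=w''\in\ell'$. This contradicts the choice of $\ell'$.
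\end{proof}

\subsection{Linear growth of the variance}
We can now prove the main result of this section.

\begin{theorem}\label{T:variance}
We have $\displaystyle\liminf_{n\to\infty}\frac1n\,\EE_o\bigl[a_2(o,x_n)^2\bigr]>0$.
\end{theorem}
\begin{proof}
By Lemma \ref{L:drift} and Proposition \ref{P:dual}(ii), there is a constant $C_0$ such that $|P^nF_{v,\xi}-F_{v,\xi}|\leq C_0$ for all $v$, $\xi$ and $n$. A subsequence of the averages $\frac1m\sum_{n<m}P^nF_{v,\xi}$ therefore converges pointwise to a harmonic function $\widetilde F_{v,\xi}$ satisfying
\begin{equation}\label{E:close}
|\widetilde F_{v,\xi}-F_{v,\xi}|\leq C_0.
\end{equation}
By \eqref{E:middle}, we have
\[
F_{v,\xi}(y)-F_{v,\xi}(o)=-a_2-(A-\alpha_v)+(B-\beta_\xi),
\]
where the right hand side is evaluated at $(o,y)$. By Lemma \ref{L:random} and Fubini's theorem, for each $n$ we can thus choose a pair $(v,\xi)$ such that $\widetilde F:=\widetilde F_{v,\xi}$ satisfies
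\begin{equation}\label{E:small}
\EE_o\bigl[(\widetilde F(x_n)-\widetilde F(o))^2\bigr]\leq C\bigl(1+\EE_o[a_2(o,x_n)^2]\bigr).
\end{equation}

Suppose that the theorem is false, so that the right hand side of \eqref{E:small} is $o(n)$ along a subsequence. Fix $N\geq1$ and let $\epsilon$ be the least non-zero value of $p(x,y)$. Put $\Phi(x):=\EE_x[(\widetilde F(x_N)-\widetilde F(x))^2]$. The process $\widetilde F(x_k)$ is a martingale, so its increments are orthogonal. Hence $\sum_{j<\lfloor n/N\rfloor}\EE_o\Phi(x_{jN})$ is at most the left hand side of \eqref{E:small}. Taking $n$ large in the subsequence, we obtain a pair $(v,\xi)$ and a vertex $x$ with $\Phi(x)\leq\epsilon^N$.

Let $y$ be joined to $x$ by a path with $k\leq N$ edges. Then $p_k(x,y)\geq\epsilon^N$, while $\EE_x[(\widetilde F(x_k)-\widetilde F(x))^2]\leq\Phi(x)$. Hence $|\widetilde F(y)-\widetilde F(x)|\leq1$. By \eqref{E:close}, we conclude that
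\begin{equation}\label{E:ball}
|\alpha_v(x,y)-\beta_\xi(x,y)|\leq2C_0+1
\end{equation}
for all $y$ within $N$ edges of $x$.

After translating $(x,v,\xi)$ by an element of $\Delta$, we may assume that $x$ lies in a fixed finite set. We let $N\to\infty$ and use the compactness of $\PP(V)\times\PP(V^*)$. This yields a triple $(x,v,\xi)$ for which \eqref{E:ball} holds for every $y\in\cV$, contradicting Proposition \ref{P:polarity}.
\end{proof}

\section{Arithmeticity of the monodromy group}

In this section, $G=\PGL_3(K)$. We first bound the growth of discrete subgroups which are not lattices, and then compare this bound with the results of \S3 and \S4.

\subsection{Discrete subgroups of infinite covolume}
For real groups, bounds of the kind we need are due to Quint \cite{Qui03} (see also Leuzinger \cite{Leu03}). They rest on the decay of matrix coefficients established by Howe and Tan \cite{HT92} and by Oh \cite{Oh02}. We need a polynomial error factor and we allow any characteristic, so we include a proof following their method.

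Let $U:=\PGL_3(\cO)$, and normalize the Haar measure of $G$ by $\vol(U)=1$. For $m,n\geq0$, let $t_{m,n}:=\diag(\varpi^{-m},1,\varpi^{n})$. The double cosets $Ut_{m,n}U$ partition $G$. We have $D(\mathfrak{o},g\mathfrak{o})=m+n$ for $g\in Ut_{m,n}U$, and $\vol(Ut_{m,n}U)\leq Cq^{2(m+n)}$.

\begin{lemma}\label{L:decay}
Let $\sigma$ be a unitary representation of $G$ without non-zero vectors fixed by $\SL_3(K)$. For every $U$-fixed vector $\phi$, we have
\[
|\langle\sigma(t_{m,n})\phi,\phi\rangle|\leq C(1+m+n)q^{-(m+n)/2}\dnorm{\phi}^2.
\]
\end{lemma}
\begin{proof}
Let $\cN:=\{1+aE_{12}+bE_{32}\}\cong K^2$, where the $E_{ij}$ are the matrix units. In a unitary representation of $\SL_2(K)$, a vector fixed by a root subgroup is fixed by the whole group \cite[\S1.4]{BHV08}. So a vector fixed by $\cN$ is fixed by the copies of $\SL_2(K)$ in the coordinates $\{1,2\}$ and $\{2,3\}$. These generate $\SL_3(K)$, and hence the vector is zero.

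Let $\Pi$ be the projection-valued measure of $\sigma|_{\cN}$ on the dual group $\widehat{\cN}\cong K^2$. We have just seen that $\Pi(\{0\})=0$. The element $t:=t_{m,n}$ acts on $\widehat\cN$ by $(\eta_1,\eta_2)\mapsto(\varpi^m\eta_1,\varpi^{-n}\eta_2)$, and $\sigma(t)\Pi(Y)\sigma(t)^{-1}=\Pi(tY)$ for each Borel set $Y$.

The measure $\mu(Y):=\dnorm{\Pi(Y)\phi}^2$ is invariant under the copy of $\GL_2(\cO)$ in the coordinates $\{1,3\}$. This group is transitive on each sphere $S_k:=\{\max\{|\eta_1|,|\eta_2|\}=q^k\}$, so the restriction of $\mu$ to $S_k$ is proportional to Haar measure. The Cauchy--Schwarz inequality now gives
\begin{align*}
|\langle\sigma(t)\phi,\phi\rangle|&\leq\sum_{k,l\in\ZZ}\mu(S_k\cap t^{-1}S_l)^{1/2}\mu(tS_k\cap S_l)^{1/2}\\
&=\sum_{k,l\in\ZZ}\mu(S_k)^{1/2}\mu(S_l)^{1/2}\frac{\vol(tS_k\cap S_l)}{\vol(tS_k)^{1/2}\vol(S_l)^{1/2}}.
\end{align*}
Each sphere fills the proportion $1-q^{-2}$ of the corresponding ball. So the last fraction is at most $(1-q^{-2})^{-1}q^{-(|j-m|+|j+n|)/2}$, where $j=k-l$. For fixed $j$, we have $\sum_k\mu(S_k)^{1/2}\mu(S_{k-j})^{1/2}\leq\dnorm{\phi}^2$. The lemma follows, because
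\[
\sum_{j\in\ZZ}q^{-(|j-m|+|j+n|)/2}\leq(m+n+3)q^{-(m+n)/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{P:count}
Let $\Delta\subset G$ be a discrete subgroup which is not a lattice. There is a constant $C$ such that, for all $R\geq0$,
\[
\#\{\delta\in\Delta\mid D(\mathfrak{o},\delta\mathfrak{o})\leq R\}\leq C(1+R)^2q^{3R/2}.
\]
\end{proposition}
\begin{proof}
Let $\sigma$ be the representation of $G$ on $L^2(\Delta\backslash G)$. The image $G^+$ of $\SL_3(K)$ is a closed normal subgroup of $G$, and $G/G^+\cong K^\times/(K^{\times})^3$ is compact. If $\psi\neq0$ were fixed by $G^+$, then the average of $|\psi|^2$ over $G/G^+$ would be a non-zero constant integrable function on $\Delta\backslash G$. This is impossible, so Lemma \ref{L:decay} applies to $\sigma$.

The function $\phi(g):=\sum_{\delta\in\Delta}1_{\delta U}(g)$ is a $U$-fixed element of $L^2(\Delta\backslash G)$. By unfolding, $\langle\sigma(g)\phi,\phi\rangle=\int_U\phi(ug)\,du$. Integrating over a double coset, we get
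\[
\#(\Delta\cap Ut_{m,n}U)=\vol(Ut_{m,n}U)\langle\sigma(t_{m,n})\phi,\phi\rangle\leq C(1+m+n)q^{3(m+n)/2}.
\]
It remains to sum over $m+n\leq R$.
\end{proof}

\subsection{Proof of Theorem \ref{T:I2} and Theorem \ref{T:I1}}
Recall that planes in $V$ correspond to points of $\PP^2(K)$. So the next statement contains Theorem \ref{T:I2}.

\begin{theorem}\label{T:discrete}
Let $\Delta\subset\PGL_3(K)$ be a discrete subgroup for which a $\Delta$-curve exists. If $\Delta$ stabilizes no plane in $V$, then it is a lattice.
\end{theorem}
\begin{proof}
Suppose that $\Delta$ is not a lattice, and consider the walk of \S2.3. By Proposition \ref{P:count} and the finiteness of $\Delta\backslash\cV$, the number of vertices $y$ with $j\leq D(o,y)<j+1$ is at most $C(1+j)^2q^{3j/2}$. By Corollary \ref{C:heat} and \eqref{E:middle}, such a vertex satisfies
\[
p_n(o,y)\leq Cq^{-3j/2}q^{-3|a_2(o,y)|/2}.
\]
The factors $q^{3j/2}$ and $q^{-3j/2}$ cancel. Since $D(o,x_n)\leq Ln$, we obtain
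\[
{\Pr}_o\bigl[|a_2(o,x_n)|\geq s\bigr]\leq C\sum_{0\leq j\leq Ln}(1+j)^2q^{-3s/2}\leq Cn^3q^{-3s/2}
\]
for all $n\geq1$ and $s\geq0$. Using this for $s\geq2\log n$, we find that $\EE_o[a_2(o,x_n)^2]=O((\log n)^2)$ as $n\to\infty$. This contradicts Theorem \ref{T:variance}.
\end{proof}

Inside a cocompact lattice, the case of an invariant plane does not occur. This gives Theorem \ref{T:I1}.

\begin{theorem}\label{T:main}
Let $\Gamma\subset\PGL_3(K)$ be a cocompact lattice, and let $\Delta\subset\Gamma$ be a subgroup for which a $\Delta$-curve exists. Then $\Delta$ has finite index in $\Gamma$.
\end{theorem}
\begin{proof}
A lattice contained in $\Gamma$ has finite index. So by Theorem \ref{T:discrete}, it suffices to show that $\Delta$ stabilizes no plane.

Suppose that $\Delta$ stabilizes a plane $H$, and choose $w\in V\setminus H$. Let $s\in G$ act by $\varpi$ on $H$ and fix $w$. For each $\delta\in\Delta$, the sequence $s^n\delta s^{-n}$ converges to an element stabilizing the line $Kw$. As $\Gamma$ is cocompact, we can write $s^n=k_n\gamma_n$ with $\gamma_n\in\Gamma$ and $k_n$ in a fixed compact set. For each $\delta$, the elements $\gamma_n\delta\gamma_n^{-1}$ then lie in a bounded, hence finite, subset of $\Gamma$.

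Since $\Delta$ is finitely generated, we may pass to a subsequence along which $k_n\to k$ and $\gamma_n\delta\gamma_n^{-1}=\gamma\delta\gamma^{-1}$ for all $\delta\in\Delta$, with $\gamma\in\Gamma$ fixed. Then
\[
(k\gamma)\delta(k\gamma)^{-1}=\lim_ns^n\delta s^{-n}
\]
stabilizes $Kw$ for every $\delta\in\Delta$. Hence $\Delta$ stabilizes a line in $V$, contrary to Lemma \ref{L:drift}.
\end{proof}

We close with a more precise form of Corollary \ref{C:I1}.

\begin{corollary}\label{C:components}
Let $\Gamma\subset\PGL_3(K)$ be a torsion-free cocompact lattice and let $Y\subset S_\Gamma$ be an algebraic curve. The preimage of $Y$ in $\Omega^3$ has finitely many irreducible components. Moreover, there is a subgroup $\Gamma'\subset\Gamma$ of finite index such that each of them is the full preimage of an irreducible algebraic curve on $S_{\Gamma'}$.
\end{corollary}
\begin{proof}
We may assume that $Y$ is irreducible. Let $X$ be its normalization and $\Delta$ the monodromy group of $X\to S_\Gamma$. The map $\Omega^3\to S_\Gamma^{\an}$ is a local isomorphism, so $X^{\an}\times_{S_\Gamma^{\an}}\Omega^3$ is the normalization of the preimage of $Y$. Its connected components correspond to the irreducible components of that preimage \cite{Con99}. They are indexed by $\Gamma/\Delta$, which is finite by Theorem \ref{T:main}.

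The subgroup $\Gamma':=\bigcap_{\gamma\in\Gamma}\gamma\Delta\gamma^{-1}$ has finite index and stabilizes each component. Hence the components are the preimages of the irreducible components of $Y\times_{S_\Gamma}S_{\Gamma'}$.
\end{proof}

\begin{thebibliography}{BHV08}

\bibitem[BPR13]{BPR13} M. Baker, S. Payne and J. Rabinoff, \textit{On the structure of non-Archimedean analytic curves}, in: Tropical and non-Archimedean geometry, Contemp. Math. 605, Amer. Math. Soc., 2013.

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe and A. Valette, \textit{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

\bibitem[BQ16]{BQ16} Y. Benoist and J.-F. Quint, \textit{Random walks on reductive groups}, Springer, 2016.

\bibitem[Ber95]{Ber95} V. Berkovich, \textit{The automorphism group of the Drinfeld half-plane}, C. R. Acad. Sci. Paris S\'er. I Math. 321 (1995).

\bibitem[BP05]{BP05} F. Breuer and R. Pink, \textit{Monodromy groups associated to non-isotrivial Drinfeld modules in generic characteristic}, in: Number fields and function fields---two parallel worlds, Progr. Math. 239, Birkh\"auser, 2005; arXiv:math/0407335.

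\bibitem[Con99]{Con99} B. Conrad, \textit{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[DM86]{DM86} P. Deligne and G. D. Mostow, \textit{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem[FK83]{FK83} H. Furstenberg and Y. Kifer, \textit{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem[Gek20]{Gek20} E.-U. Gekeler, \textit{Invertible functions on non-archimedean symmetric spaces}, Algebra Number Theory 14 (2020); arXiv:1904.00844.

\bibitem[GI63]{GI63} O. Goldman and N. Iwahori, \textit{The space of $\mathfrak{p}$-adic norms}, Acta Math. 109 (1963).

\bibitem[Gor69]{Gor69} M. I. Gordin, \textit{The central limit theorem for stationary processes}, Dokl. Akad. Nauk SSSR 188 (1969).

\bibitem[GS75]{GS75} P. Griffiths and W. Schmid, \textit{Recent developments in Hodge theory: a discussion of techniques and results}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.

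\bibitem[HT92]{HT92} R. Howe and E.-C. Tan, \textit{Non-abelian harmonic analysis}, Springer, 1992.

\bibitem[Jun21]{Jun21} D. Junger, \textit{Un autre calcul des fonctions inversibles sur l'espace sym\'etrique de Drinfeld}, arXiv:2111.10274.

\bibitem[Kur80]{Kur80} A. Kurihara, \textit{Construction of $p$-adic unit balls and the Hirzebruch proportionality}, Amer. J. Math. 102 (1980).

\bibitem[LP82]{LP82} \'E. Le Page, \textit{Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, in: Probability measures on groups, Lecture Notes in Math. 928, Springer, 1982.

\bibitem[Leu03]{Leu03} E. Leuzinger, \textit{Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces}, Comment. Math. Helv. 78 (2003).

\bibitem[Mar91]{Mar91} G. A. Margulis, \textit{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mum79]{Mum79} D. Mumford, \textit{An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. 101 (1979).

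\bibitem[Mus78]{Mus78} G. A. Mustafin, \textit{Nonarchimedean uniformization}, Math. USSR Sb. 34 (1978).

\bibitem[NR98]{NR98} T. Napier and M. Ramachandran, \textit{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. 11 (1998).

\bibitem[Nor83]{Nor83} M. V. Nori, \textit{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) 16 (1983).

\bibitem[Nor86]{Nor86} M. V. Nori, \textit{A nonarithmetic monodromy group}, C. R. Acad. Sci. Paris S\'er. I Math. 302 (1986).

\bibitem[Oh02]{Oh02} H. Oh, \textit{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem[Qui03]{Qui03} J.-F. Quint, \textit{Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini}, Travaux math\'ematiques 14 (2003).

\bibitem[RZ96]{RZ96} M. Rapoport and Th. Zink, \textit{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.

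\bibitem[Thu05]{Thu05} A. Thuillier, \textit{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov}, thesis, Universit\'e de Rennes 1, 2005.

\bibitem[Var98]{Var98} Y. Varshavsky, \textit{$p$-adic uniformization of unitary Shimura varieties}, Publ. Math. IH\'ES 87 (1998).

\bibitem[Ven88]{Ven88} T. N. Venkataramana, \textit{On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}, Invent. Math. 92 (1988).

\bibitem[Wei20]{Wei20} F.-T. Wei, \textit{On Kronecker terms over global function fields}, Invent. Math. 220 (2020); arXiv:1802.06987.

\end{thebibliography}

\end{document}
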